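\documentclass{amsart}
\usepackage{natbib}
\usepackage{amssymb}
\bibpunct{[}{]}{;}{a}{,}{,}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\V}{\mbox{\sc Zero}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Singly Exponential Precision for $p$-adic Equations]{Complete Hensel Lifting:\\
Singly Exponential Precision for Singular $p$-adic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
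Given integer polynomials of degree at most $d$ in $n$ variables and a prime $p$,
we ask for an $N$ such that solvability modulo $p^N$ implies solvability in $\ZZ_p$.
For non-singular systems, Hensel's lemma gives a singly exponential $N$.
For arbitrary systems, the bounds that descend from the work of Greenberg and of
Birch and McCann are doubly exponential in $n$.
We prove a singly exponential bound with no hypothesis on the singularities.
Over every Henselian discrete valuation ring of characteristic $0$,
we show that the slope in Greenberg's approximation theorem is at most
$(2n)^{O(n^2)}d^n$; it can be as large as $d^n$.
The proof covers the variety by smooth charts whose degrees are linear in $d$ and
singly exponential in $n$, and then applies an evaluation bound
at the points where Hensel's test fails in every chart.
As a consequence, solvability of polynomial equations over $\ZZ_p$ is in NEXP.
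\end{abstract}

\maketitle

\section{Introduction}

Given a prime $p$ and a system $f=(f_1,\dots,f_s)$ of integer polynomials in $n$
variables, the task is to decide whether $f$ has a zero in $\ZZ_p^n$, and to locate its
zeros to a prescribed accuracy.
By compactness, a zero exists if and only if $f\equiv 0\pmod{p^N}$ is solvable for every $N$.
We want to know in advance which $N$ is large enough, in terms of $n$, a bound $d$ on the
degrees, and a bound $2^h$ on the absolute values of the coefficients.
We call this the \textbf{precision problem}.

The \textbf{algebraic approach} to $p$-adic equations eliminates variables one at a time
\citep{cohen}. It is general but costly.
The \textbf{numerical approach} subdivides $\ZZ_p^n$ into residue classes, discards those on
which $f$ visibly does not vanish, and applies Hensel's lemma to the rest.
Near a singular zero neither test need ever succeed, so the numerical approach requires a
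stopping depth. Such a depth has been available in two situations:
\begin{itemize}
\item (H0) The system is non-singular, in the sense that a Jacobian minor of the
  appropriate size is non-zero at each complex zero. Hensel's lemma and the arithmetic
  Nullstellensatz \citep{kps} then give a singly exponential depth.
\item (H1) The system is arbitrary, and one descends through its iterated singular loci.
  The resulting depth is doubly exponential in $n$.
\end{itemize}

The descent in (H1) goes back to \citet{greenberg} and \citet{birch-mccann}.
Greenberg proved that for a system over a Henselian discrete valuation ring (excellent, which
is automatic in characteristic $0$) there are constants $a,b$ with the following property.
A point at which $f$ has valuation greater than $a\gamma+b$ agrees with a true zero to
order greater than $\gamma$. We call $a$ the \textbf{slope}.
The effective bounds on the slope known to us are polynomial in $d$, with an exponent
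that is exponential in $n$; see the survey \citep{rond}.
Birch and McCann attached to $f$ an integer $\Delta\neq0$ such that, for every $p$,
solvability modulo a power of $p$ not dividing $\Delta$ implies solvability in $\ZZ_p$.
Their estimate was improved by \citet{chistov-karpinski} and \citet{chistov22},
who obtain $\log|\Delta|\le (h+1)(nd)^{2^n n^{O(1)}}$.
These are the best general bounds that we know of.
The standard examples force only a singly exponential precision.

Over $\RR$ and $\CC$ there is no such gap. Singly exponential bounds are classical
\citep{bpr}, feasibility has long been known to lie in PSPACE \citep{canny}, and it has
recently been placed in the counting hierarchy \citep{ags,meiburg}.
The real bounds rest on the critical point method. That method does not transfer directly,
because a function on a compact $p$-adic manifold need not have a critical point.

Our starting point is the way \citet{bcgy} make a numerical subdivision algorithm complete
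for singular real curves. They keep the numerical test wherever it works.
For what remains, they show that the relevant extreme value of an auxiliary function is a
critical value, and that a non-zero critical value cannot be smaller than an explicit
\textbf{evaluation bound}. The bound serves only as a stopping criterion.
We follow the same plan. We remove the points at which some Hensel test succeeds, and
bound $|f|$ from below on the rest. Finitely many divisorial valuations take the place of
the critical points.

This paper closes the exponential gap in the precision problem. Put
$$D:=(2n^2)^n d .$$
Our main result (Theorem~\ref{thm:main}) has two parts.
First, over every Henselian discrete valuation ring of characteristic $0$, one may take the slope
$$E:=(n+1)^{n+1}D^n=(n+1)^{n+1}(2n^2)^{n^2}\,d^n .$$
No slope below $d^n$ works for all systems, so this is optimal up to a factor depending only on $n$.
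Second, for integer systems one may take
$$\log_2|\Delta|\le (h+1)D^{O(n^3)},$$
and for each single prime the precision $N=(h+1)D^{O(n^2)}$ suffices.
It follows that solvability over $\ZZ_p$ is in NEXP (Corollary~\ref{cor:nexp}).
We do not obtain a deterministic singly exponential algorithm,
and we do not treat inequations or fields of positive characteristic.

The geometric half of the proof may be of separate interest.
It partitions any affine variety in characteristic $0$ into at most $2D^{n^2}$ smooth pieces,
described by polynomials of degree at most $D$ (Theorem~\ref{thm:cover}).
The smooth stratifications of \citet{gabrielov-vorobjov} have doubly exponential complexity.
The closest earlier result is that of \citet{chistov03}, who covers a variety by $C(n)d^n$ smooth
pieces. His count is better than ours as a function of $d$, but to our knowledge
his factor $C(n)$ was not shown to be singly exponential.

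Several tools are borrowed. The use of vanishing theorems to produce hypersurfaces of low degree
is due to \citet{esnault-viehweg}; we use it in the form found in \citep{ein-lazarsfeld,lazarsfeld}.
Traces of Bezoutians are standard in work on the effective Nullstellensatz \citep{sabia-solerno}.
Testing an inequality on finitely many divisorial valuations is the method of \citet{ljt}.
What we add is a descent in which the degrees grow by a factor of only $2n^2$ per step,
and an evaluation bound whose slope does not depend on the number of charts.

\subsection{Overview of Paper}
\begin{itemize}
\item Section 2 fixes notation and states the results that we quote.
\item Section 3 recalls Hensel's test and formulates it for charts.
\item Section 4 covers an arbitrary variety by charts of small degree and height.
\item Section 5 proves the evaluation bound.
\item Section 6 combines the two to prove the main theorem, and gives lower bounds.
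\item Section 7 presents the resulting subdivision algorithm.
\item Section 8 lists open problems.
\end{itemize}

\section{Basic Terminology and Algebraic Facts}

Throughout, $n,d\ge1$, $X=(X_1,\dots,X_n)$, and $D,E$ are as in the introduction.
Note that $D\ge\max\{n+1,d+1\}$. The constants in $O(\cdot)$ are absolute and effective.
Logarithms are to base $2$. The \textbf{height} of an integer polynomial is the logarithm of
the largest absolute value of its coefficients. The height of a point with algebraic
coordinates is its absolute logarithmic Weil height.

Let $K$ be a subfield of $\CC$. For $F\subseteq K[X]$, let $\V(F)\subseteq\CC^n$ be its zero set.
A \textbf{component} of $\V(F)$ means a $K$-irreducible component unless we say otherwise.
For $z\in\V(F)$, we write $\dim_z\V(F)$ for the largest dimension of a component through $z$.
By the Nullstellensatz, an inclusion between constructible sets defined over $K$ remains
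true for points with coordinates in any extension field of $K$.

The letter $\cO$ without a subscript denotes a discrete valuation ring (DVR) whose fraction
field $L$ has characteristic $0$. The residue characteristic is arbitrary.
We write $\pi$ for a uniformizer and $v$ for the valuation, with $v(\pi)=1$ and $v(0)=\infty$.
For a tuple, $v$ denotes the least valuation of an entry.
For a polynomial, it denotes the least valuation of a coefficient.

\medskip
{\bf Algebraic Facts.} We use four known results.

\begin{proposition}[B\'ezout inequality, \citealp{heintz}]\label{pro:bezout}
If the members of $F$ have degree at most $e\ge1$, then $\V(F)$ has at most $e^n$ components.
\end{proposition}

Let $\fa$ be a non-zero ideal sheaf on $\PP^n_K$, and let $\mu:\widetilde{\PP}\to\PP^n_K$ be a log
resolution of it. Write $\fa\cdot\cO_{\widetilde{\PP}}=\cO_{\widetilde{\PP}}(-A)$, and let
$K_\mu$ be the relative canonical divisor. For rational $t>0$, the \textbf{multiplier ideal} is
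$$\cJ(\fa^t):=\mu_*\cO_{\widetilde{\PP}}(K_\mu-\lfloor tA\rfloor)\subseteq\cO_{\PP^n}.$$

\begin{proposition}[Nadel vanishing and Mumford regularity,
{\citealp[\S9.4, \S1.8]{lazarsfeld}}]\label{pro:nadel}
Suppose that $\fa$ is generated by forms of degree $e$.
Then $H^i(\PP^n,\cJ(\fa^t)(m))=0$ for all $i>0$ and all integers $m>te-n-1$.
Consequently, $\cJ(\fa^t)(m)$ is generated by its global sections for every integer $m\ge te$.
\end{proposition}

The reference works over $\CC$. Both conclusions descend to $K$ by flat base change.

\begin{proposition}[Arithmetic B\'ezout inequality, {\citealp[\S2.2]{kps}}]\label{pro:height}
Suppose that the members of $F$ have degree at most $e$, and that each coefficient is either
a root of unity or an integer of absolute value at most $2^h$.
Then every isolated point of $\V(F)$ has height $O(ne^n(h+n))$.
\end{proposition}

\begin{proposition}[{\citealp[Theorems 11.5, 15.6]{matsumura}}; {\citealp[Tag 07QW]{stacks}}]
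\label{pro:normal}
Let $B\supseteq\cO$ be a domain, finitely generated over $\cO$, whose fraction field has
transcendence degree $n$ over $L$. Its normalization $\widetilde B$ is finite over $B$, and is the
intersection of its localizations at the primes of height one.
If such a prime contains $\pi$, then its residue field has transcendence degree $n$ over $\cO/\pi\cO$.
\end{proposition}

Finiteness holds because a DVR of characteristic $0$ is excellent.
The last assertion is the dimension formula.

\section{Algorithm of Hensel}

Let $R$ be a domain of characteristic $0$. A \textbf{chart} over $R$ is a pair $(g,Q)$ such that
\begin{itemize}
\item $g=(g_1,\dots,g_c)$ is a tuple of non-zero elements of $R[X]$, with $1\le c\le n$;
\item $Q=Mq$, where $M$ is a $c\times c$ minor of the Jacobian matrix of $g$, and $q\in R[X]$.
\end{itemize}
Its \textbf{locus} is $\V(g)\setminus\V(Q)$, which is smooth of dimension $n-c$ if it is non-empty.
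We call $(g,Q)$ a \textbf{chart of $f$} if its locus lies in $\V(f)$.
The degree of a chart is the largest degree among $g_1,\dots,g_c,Q$, and similarly for its height.

Suppose that $R\subseteq\cO$ and that $f$ has coefficients in $R$.
The numerical approach uses two predicates on a point $x\in\cO^n$ and integers $N,\gamma\ge0$:
\begin{itemize}
\item $C_0(x,N)$ holds if $v(f(x))<N$.
\item $C_1(x,\gamma)$ holds in the chart $(g,Q)$ if $Q(x)\ne0$ and $v(g(x))>2v(Q(x))+\gamma$.
\end{itemize}
If $C_0(x,N)$ holds, then the ball $x+\pi^N\cO^n$ contains no zero of $f$.
The second predicate is Hensel's test.

\begin{lemma}\label{lem:hensel}
Let $\cO$ be Henselian. If $C_1(x,\gamma)$ holds in a chart of $f$,
then $f$ has a zero $y\in\cO^n$ with $v(y-x)>\gamma$.
\end{lemma}

\begin{proof}
Number the variables so that $M$ involves the first $c$ of them.
Let $J$ be the corresponding $c\times c$ Jacobian matrix at $x$, let $J^*$ be its adjugate,
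and put $m:=\det J$. Since $q(x)\in\cO$, we have $v(m)\le v(Q(x))<\infty$.
For $u\in\cO^c$,
$$g(x+m(u,0))=g(x)+mJu+m^2\rho(u),$$
where $\rho$ has coefficients in $\cO$ and no terms of degree below $2$.
This vanishes if and only if
$$u+J^*\rho(u)=-m^{-2}J^*g(x).$$
The right side has positive valuation, and the left side has the identity as its Jacobian at $u=0$.
As $\cO$ is Henselian, there is a solution $u\in\pi\cO^c$.
Since $v(\rho(u))\ge2v(u)$, it satisfies $v(u)\ge v(g(x))-2v(m)$.
Put $y:=x+m(u,0)$. Then $g(y)=0$ and
$$v(y-x)\ge v(g(x))-v(m)>v(Q(x))+\gamma .$$
Hence $v(Q(y))=v(Q(x))<\infty$. So $y$ lies in the locus of the chart, and $f(y)=0$.
\end{proof}

The classical algorithm subdivides until $C_0$ or $C_1$ holds, with $g$ taken from $f$ itself.
It is not complete. For $p=3$ and $f=X_1^2+X_2^2$, the only zero is the origin,
and neither predicate ever holds there. The polynomial $X_1^2+X_2^2-3^{2m+1}$ has no zero,
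yet it agrees with the first one modulo $3^{2m+1}$.

\section{Extension to Singular Varieties}

\subsection{The Na\"{\i}ve Descent}

To make Hensel's test complete, one needs charts whose loci cover $\V(f)$.
The obvious construction takes a component $W$, finds equations that define it with
multiplicity one, removes the set where their Jacobian drops rank, and continues with that set.
Suppose that the current equations have degree $e$ and that $W$ has codimension $c$.
The usual reduced equations for $W$ come from projections, and their degree may reach
$\deg W$, which may be $e^c$. Repeating this step gives doubly exponential degrees.

We make two changes. First, we ask for reduced equations only at the generic point of $W$,
and show that degree $ce$ is then enough.
Second, we do not try to remove the singular locus of $\V(f)$, which can be expensive.
For instance, two general surfaces of degree $2m$ in $3$-space that have multiplicity $m$ along
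a line meet in that line and a residual curve, and the curve crosses the line at $2m^2$ points.
A polynomial that vanishes at these points, but not on the line, has degree at least $2m^2$.
Our construction keeps the whole line as one smooth piece.

\subsection{Equations of Low Degree for a Component}

\begin{lemma}\label{lem:reduced}
Let $F\subseteq K[X]$ consist of polynomials of degree at most $e$, not all zero, and let $W$ be a
component of $\V(F)$ of codimension $c$. The polynomials of degree at most $ce$ that vanish on $W$
generate the maximal ideal $\fm_\eta$ of the local ring $\cO_\eta$ of affine space at the
generic point $\eta$ of $W$.
\end{lemma}

\begin{proof}
Let $\fa$ be the ideal sheaf on $\PP^n_K$ generated by the homogenizations of $F$ to degree $e$.
The closure $\overline W$ is a component of the zero set of $\fa$.
Choose a log resolution $\mu$ of $\fa$ that factors through the blow-up of $\overline W$, and write
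$$A=\sum a_\Gamma\Gamma,\qquad K_\mu=\sum k_\Gamma\Gamma,$$
where $\Gamma$ runs over prime divisors.
Let $\mathcal G$ be the finite set of those $\Gamma$ with $\mu(\Gamma)=\overline W$.
Each of them has $a_\Gamma\ge1$. The blow-up contributes one with $k_\Gamma=c-1$. Therefore
$$t:=\min_{\Gamma\in\mathcal G}\frac{k_\Gamma+1}{a_\Gamma}\le c .$$

The stalk $\cJ(\fa^t)_\eta$ consists of those $g\in\cO_\eta$ with
$$\ord_\Gamma g\ge\lfloor ta_\Gamma\rfloor-k_\Gamma
\quad\text{whenever }\eta\in\mu(\Gamma).$$
If $\mu(\Gamma)$ strictly contains $\overline W$, then it does not lie in the zero set of $\fa$.
In that case $a_\Gamma=0$, and the condition holds automatically.
If $\Gamma\in\mathcal G$, then the right side is at most $1$, and it equals $1$ for a $\Gamma$
attaining the minimum. For $\Gamma\in\mathcal G$ and $g\in\cO_\eta$, we have $\ord_\Gamma g\ge1$ exactly when $g\in\fm_\eta$.
Hence $\cJ(\fa^t)_\eta=\fm_\eta$.

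By Proposition~\ref{pro:nadel}, $\cJ(\fa^t)(ce)$ is globally generated. Its sections dehomogenize
to polynomials of degree at most $ce$ that lie in $\fm_\eta$ and generate it.
\end{proof}

In characteristic $0$, the differential embeds $\fm_\eta/\fm_\eta^2$ in the space of $1$-forms at
$\eta$. So any set of polynomials generating $\fm_\eta$ contains $c$ members whose Jacobian
matrix has rank $c$ at $\eta$. Their zero set has $W$ as a component, but may have others,
of any dimension. The next lemma removes those cheaply.

\begin{lemma}\label{lem:separate}
Let $W$ be a $K$-irreducible variety of codimension $c$. Let $g_1,\dots,g_c\in K[X]$ have degree at
most $k$, vanish on $W$, and have Jacobian matrix of rank $c$ at the generic point of $W$.
Then some $q\in K[X]$ of degree at most $c(k-1)$ vanishes on $\V(g)\setminus W$, but not
identically on $W$.
\end{lemma}

\begin{proof}
Make a linear change of coordinates over $K$, and write $X=(Y,Z)$ with $Z=(Z_1,\dots,Z_c)$,
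so that the projective closure of $W$ misses the subspace $Y=0$ of the hyperplane at infinity.
Then $W$ is finite over $Y$-space, and $|z|\le C(1+|y|)$ for all $(y,z)\in W$ and some constant $C$.
The projection of $W$ is generically \'etale, and the tangent space at a general point is the
kernel of the Jacobian matrix of $g$. So $\det(\partial g/\partial Z)$ is not identically zero on $W$.

Choose polynomials $b_{ij}$ of degree at most $k-1$ with
$$g_i(Y,Z)-g_i(Y,Z')=\sum_{j=1}^c b_{ij}(Y,Z,Z')\,(Z_j-Z'_j),$$
and put $\beta:=\det(b_{ij})$. Then $\beta(Y,Z,Z)=\det(\partial g/\partial Z)$.
Let $\zeta\in K[W]^c$ be the restriction of $Z$ to $W$, and define
$$q(Y,Z):=\Tr_{K(W)/K(Y)}\,\beta(Y,Z,\zeta),$$
where the trace is applied to the coefficient of each monomial in $Z$.
Since $K[W]$ is integral over $K[Y]$, we have $q\in K[Y,Z]$.

For general $y$, the value $q(y,z)$ is the sum of $\beta(y,z,z')$ over the points $(y,z')$ of $W$.
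By continuity and the bound on $|z'|$, for every $y$ it is such a sum, possibly with repeated terms.
The same bound gives $|q(y,z)|\le C'(1+|y|+|z|)^{c(k-1)}$, so $\deg q\le c(k-1)$.

Let $(y,z)\in\V(g)$ and $(y,z')\in W$ with $z\neq z'$.
The matrix $(b_{ij}(y,z,z'))$ annihilates $z-z'$, so $\beta(y,z,z')=0$.
Thus $q$ vanishes on $\V(g)\setminus W$. At a general point of $W$ exactly one term survives,
and there $q=\det(\partial g/\partial Z)\neq0$.
\end{proof}

\subsection{Covering Statement}

We build a tree whose nodes are finite subsets of $K[X]$.
Put $e_j:=(2n^2)^jd$, so that $e_n=D$.
A node at level $j$ consists of polynomials of degree at most $e_j$, not all zero.
The root, at level $0$, is $f$. Each node $F$ at a level $j<n$ is processed as follows.

\medskip
STEP 1: EQUATIONS.
For each component $W$ of $\V(F)$, let $G_W$ be the $K$-vector space of polynomials of degree at most
$ne_j$ that vanish on $W$. Different components may give the same space.
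Fix a basis of each space that occurs.

STEP 2: CHARTS.
For each $W$, of codimension $c$, use Lemma~\ref{lem:reduced} to choose $c$ basis elements
$g_W$ of $G_W$ and a Jacobian minor $M_W$ of $g_W$ that is not identically zero on $W$.
Use Lemma~\ref{lem:separate} to choose $q_W$, of degree at most $n^2e_j$, that vanishes on
$\V(g_W)\setminus W$ but not identically on $W$.
Put $Q_W:=M_Wq_W$, and record the chart $(g_W,Q_W)$. Its degree is at most $2n^2e_j=e_{j+1}$.

STEP 3: CHILDREN.
For each space $G$ that occurs in Step 1, create the child
$$F_G:=(\text{the basis of }G)\ \cup\ \{Q_W: G_W=G\}.$$

\medskip
Since $F\subseteq G$, we have $\V(F_G)\subseteq\V(G)\subseteq\V(F)$.
The locus $S_W$ of the chart $(g_W,Q_W)$ lies in $W$, and $W\subseteq\V(G_W)\subseteq\V(g_W)$. Hence
\begin{equation}\label{eq:locus}
S_W=W\setminus\V(Q_W)=\V(G_W)\setminus\V(Q_W).
\end{equation}
In particular, every recorded chart is a chart of $f$.

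\begin{theorem}[Covering]\label{thm:cover}
Let $f$ be a finite subset of $K[X]$ whose members have degree at most $d$ and are not all zero.
The construction records at most $2D^{n^2}$ charts of $f$, each of degree at most $D$,
and their loci cover $\V(f)$. Moreover, one can choose a Zariski open subset of each
locus so that these subsets partition $\V(f)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{pro:bezout}, each node has at most $D^n$ charts and at most $D^n$ children.
So there are at most $D^n+D^{2n}+\dots+D^{n^2}\le2D^{n^2}$ charts.

At each node, list the spaces $G$ so that $G$ precedes $G'$ whenever $G\supsetneq G'$.
We route a point $z\in\V(f)$ down the tree, starting at the root.
Suppose that $z$ has reached a node $F$ at a level below $n$, with $z\in\V(F)$.
Let $G$ be the first space at this node with $z\in\V(G)$. There is one, because $z$ lies on a component.
If $Q_W(z)\neq0$ for some $W$ with $G_W=G$, then $z\in S_W$ by \eqref{eq:locus}, and $z$ stops at $W$.
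Otherwise $z\in\V(F_G)$, and $z$ moves to the child $F_G$.

We claim that in the second case
\begin{equation}\label{eq:drop}
\dim_z\V(F_G)<\dim_z\V(F).
\end{equation}
Suppose that a component $W$ of $\V(F)$ passes through $z$ and lies in $\V(F_G)$.
Then $G\subseteq G_W$ and $z\in\V(G_W)$. The choice of $G$ forces $G_W=G$.
But then $Q_W\in F_G$, and $Q_W$ is not identically zero on $W$, a contradiction.
So each component of $\V(F_G)$ through $z$ is properly contained in a component of $\V(F)$
through $z$. This proves \eqref{eq:drop}.

At the root, $\dim_z\V(f)\le n-1$. By \eqref{eq:drop}, $z$ cannot reach level $n$.
Hence it stops, and the loci cover $\V(f)$.

It remains to obtain the partition. Let $W\ne W'$ be components at the same node with
$G_W=G_{W'}$. By \eqref{eq:locus}, $S_W\cap S_{W'}$ is open in $W$ and contained in $W'$, so it is empty.
Thus each point stops at exactly one component.
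A point of $S_W$ lies in the zero set of every node on the path to $W$. So it stops at $W$
if and only if it avoids $\V(G')$ for each space $G'$ that precedes, at some node of that path,
the space used by the path. This is an open condition.
\end{proof}

REMARKS:
\\ 1. The pieces need not satisfy the frontier condition or Whitney's conditions.
The boundary of a piece may meet another piece of the same dimension, as in the example of the line.
\\ 2. Take $K=\RR$. Any $s$ polynomials of degree at most $d$ have $(2sd)^{O(n)}$ realizable sign
conditions \citep{bpr}. Apply Theorem~\ref{thm:cover} to the equations of each sign condition.
The real points of each piece form an analytic manifold, and the strict inequalities select an open subset of it.
So every semi-algebraic set defined by these polynomials is a disjoint union of
$(2sd)^{O(n)}D^{n^2}$ analytic manifolds, each described by polynomials of degree at most $D$.

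\subsection{Heights of the Charts}

\begin{lemma}\label{lem:basis}
Let $F\subseteq\ZZ[X]$ have degree at most $D$ and height at most $h$.
Let $U$ be a union of components of $\V(F)$ over $\QQ$, and let $k\le D$.
The space $G$ of rational polynomials of degree at most $k$ that vanish on $U$
has a basis of integer polynomials of height at most $(h+1)D^{O(n)}$.
\end{lemma}

\begin{proof}
If $U$ is empty, take the monomials. Otherwise let $U_1$ be an irreducible component of $U$ over $\CC$.
Choose coordinates $X_i$, $i\in I$, that form a transcendence basis of its function field.
Some dense open $U_1^\circ\subseteq U_1$ meets no other complex component of $\V(F)$
and projects to $\CC^I$ with finite fibers.
The image of each non-empty open subset of $U_1^\circ$ contains a dense open subset of $\CC^I$,
and hence a tuple of roots of unity.
So the points $\xi\in U_1^\circ$ whose coordinates $\xi_i$, $i\in I$, are roots of unity are
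Zariski dense in $U_1$.
Each of them is an isolated zero of $F\cup\{X_i-\xi_i:i\in I\}$.
By Proposition~\ref{pro:height}, its height is at most $H=(h+1)D^{O(n)}$.

Thus $U$ has a Zariski dense set of points of height at most $H$.
Among them choose $\xi^1,\dots,\xi^m$ such that the conditions $g(\xi^l)=0$ are independent
and define $G\otimes\overline\QQ$. Here $m\le(k+1)^n$.
The matrix of these conditions has rows of projective height at most $kH$.
So its vector of $m\times m$ minors has projective height at most $mkH+\log m!$.

Fix a non-zero minor. There is a unique basis of $G\otimes\overline\QQ$ that restricts to the
standard basis on the coordinates outside this minor. By uniqueness it is Galois invariant, hence rational.
By Cramer's rule, each of its members is proportional to a vector whose non-zero entries are
$m\times m$ minors, up to sign. Scaled to have coprime integer coefficients, it therefore has height
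at most $mkH+\log m!=(h+1)D^{O(n)}$.
\end{proof}

\begin{corollary}\label{cor:height}
If $f\subseteq\ZZ[X]$ has height at most $h$, then the charts of Theorem~\ref{thm:cover}
can be chosen over $\ZZ$ with height at most $(h+1)D^{O(n^2)}$.
\end{corollary}

\begin{proof}
Suppose that the nodes at level $j$ have height at most $h_j$.
In Step 1, use the bases given by Lemma~\ref{lem:basis}.
In Step 2, apply that lemma to the system $g_W$, the union of its components other than $W$,
and the degree $k=n^2e_j$.
By Lemma~\ref{lem:separate}, some member of the resulting basis is not identically zero on $W$;
take it as $q_W$. Forming $M_W$ and $Q_W$ involves at most $n+1$ factors per term.
So the charts at level $j$ and the nodes at level $j+1$ have height at most some $h_{j+1}$ with
$h_{j+1}+1\le(h_j+1)D^{O(n)}$. There are $n$ levels.
\end{proof}

\section{Evaluation Bounds}

Let $R$ be a domain of characteristic $0$ with fraction field $K$.
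Fix a non-zero $\varphi\in R[X]$ of degree at most $D$.
Fix also a finite set $\cU\subseteq K(X)$ that contains $X_1,\dots,X_n$.
Each $u\in\cU$ is given as a quotient $a/b$, with $a,b\in R[X]$, $\deg a\le2D$ and $\deg b\le D$.
We bound $|\varphi|$ from below at points where the members of $\cU$ are not too large.
The slope of the bound must not depend on $|\cU|$.

\begin{theorem}[Evaluation Bound]\label{thm:ev}
There is a non-zero $\Delta(\varphi,\cU)\in R$ with the following property.
Let $\cU'\subseteq\cU$ contain $X_1,\dots,X_n$, and suppose that $\varphi$ is invertible in the ring
$K[\cU']$. Let $\cO\supseteq R$ be a DVR, let $\gamma\ge0$ be an integer, and let $x\in\cO^n$.
If for every $u\in\cU'$ the denominator of $u$ is non-zero at $x$ and $v(u(x))\ge-\gamma$, then
$$v(\varphi(x))\le E\gamma+v(\Delta(\varphi,\cU)).$$
If $R=\ZZ$, and $\varphi$ and all numerators and denominators have height at most $H$, then
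$\Delta(\varphi,\cU)$ can be taken to be the least common multiple of at most $|\cU|^n$ integers,
each of height at most $(H+1)D^{O(n^2)}$.
\end{theorem}

The proof needs two lemmas. The first gives an equation for $\varphi$ over any $n$ members of $\cU$.

\begin{lemma}\label{lem:relation}
For any $u_1,\dots,u_n\in\cU$ there is $P\in R[U_1,\dots,U_n,T]$, of degree at most $E$, such that
$$P(u_1,\dots,u_n,\varphi)=0\qquad\text{and}\qquad P(U,0)\neq0 .$$
If $R=\ZZ$ and $H$ is as in Theorem~\ref{thm:ev}, then $P$ can be chosen of height at most $(H+1)D^{O(n^2)}$.
\end{lemma}

\begin{proof}
Let $b$ be the product of the $n$ denominators, and put $D':=(n+1)D$, so that $E=(n+1)D'^n$.
The polynomials $b$, $bu_1,\dots,bu_n$ and $b\varphi$ have degree at most $D'$.
So each monomial of degree at most $E$ in $u_1,\dots,u_n,\varphi$, multiplied by $b^E$, is a
polynomial of degree at most $ED'$. The number of these monomials is
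$$\binom{E+n+1}{n+1}=\frac{E+n+1}{n+1}\binom{E+n}{n}>D'^n\binom{E+n}{n}\ge\binom{ED'+n}{n}.$$
Hence they satisfy a non-trivial linear relation over $R$.
Divide it by the largest power of $T$ that divides it, which is allowed because $\varphi\ne0$.

For $R=\ZZ$, the linear system has $D^{O(n^2)}$ equations, with entries of height at most
$(H+1)D^{O(n)}$. Cramer's rule gives the stated height.
\end{proof}

The second lemma replaces the critical point argument. It says that the smallest absolute value of $\varphi$
is controlled by finitely many valuations, and that at each of them only $n$ generators matter.

\begin{lemma}\label{lem:divisor}
Let $B=\cO[z_1,\dots,z_m]\subseteq L(X)$ have fraction field $L(X)$, and let $\varphi\in B$ be
invertible in $B[1/\pi]$. Let $\lambda\ge0$ be an integer. Suppose that for every set $I$ of $n$
indices there is a polynomial $P_I$ over $\cO$ in $n$ variables with
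$$v(P_I)\le\lambda\qquad\text{and}\qquad P_I\big((z_i)_{i\in I}\big)\in\varphi B .$$
Then $v(\psi(\varphi))\le\lambda$ for every $\cO$-algebra homomorphism $\psi:B\to\cO$.
\end{lemma}

\begin{proof}
We first show that $\pi^\lambda/\varphi$ lies in the normalization $\widetilde B$.
By Proposition~\ref{pro:normal}, it is enough to check this in $\widetilde B_\fp$
for each prime $\fp$ of height one.

If $\pi\notin\fp$, then $\varphi$ is a unit of $\widetilde B_\fp$.
If $\pi\in\fp$, then the residue field of $\fp$ has transcendence degree $n$ over $\cO/\pi\cO$.
It is algebraic over the field generated by the residues of the $z_i$, because $\widetilde B$ is finite over $B$.
So for some set $I$ of $n$ indices, the residues of the $z_i$, $i\in I$, are algebraically independent.
Write $P_I=\pi^{\lambda'}P^*$ with $v(P^*)=0$ and $\lambda'\le\lambda$.
Then $P^*((z_i)_{i\in I})$ has non-zero residue, and is a unit of $\widetilde B_\fp$.
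Hence $\varphi$ divides $\pi^{\lambda'}$ in $\widetilde B_\fp$.

Since $\pi^\lambda/\varphi$ is integral over $B$, there is an identity
$$\pi^{\lambda k}+b_1\pi^{\lambda(k-1)}\varphi+\dots+b_k\varphi^k=0,\qquad b_i\in B .$$
Apply $\psi$. If $v(\psi(\varphi))>\lambda$, the first term has smaller valuation than every other
term, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ev}]
For each $n$-element subset of $\cU$, choose $P$ as in Lemma~\ref{lem:relation}, and
choose a non-zero coefficient of $P(U,0)$.
Let $\Delta:=\Delta(\varphi,\cU)$ be a non-zero common multiple of these coefficients in $R$,
the least one if $R=\ZZ$. The last assertion of the theorem is then immediate.

For $u\in\cU'$, put $z_u:=u$ if $u$ is one of the $X_i$, and $z_u:=\pi^\gamma u$ otherwise.
Let $B:=\cO[z_u:u\in\cU']$. It contains $\cO[X]$, and hence $\varphi$.
Since $B[1/\pi]=L[\cU']\supseteq K[\cU']$, the element $\varphi$ is invertible in $B[1/\pi]$.
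By the hypothesis on $x$, evaluation at $x$ is a homomorphism $\psi:B\to\cO$.

Let $u_1,\dots,u_n$ be distinct members of $\cU'$, with chosen relation $P$.
Because $\deg P\le E$, the expression $\pi^{E\gamma}P(u_1,\dots,u_n,T)$ is a polynomial in
$z_{u_1},\dots,z_{u_n},T$ over $\cO$. Each of its coefficients is the corresponding coefficient
of $P$ multiplied by $\pi^j$, for some $j$ with $0\le j\le E\gamma$.
Let $P_I$ be its part that is free of $T$. Then $v(P_I)\le E\gamma+v(\Delta)$.
Setting $T=\varphi$ shows that $P_I(z_{u_1},\dots,z_{u_n})\in\varphi B$.
Now apply Lemma~\ref{lem:divisor} with $\lambda=E\gamma+v(\Delta)$.
\end{proof}

\section{Lifting Approximate Zeros}

We can now prove the main result.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $R$ be a domain of characteristic $0$, and let $f_1,\dots,f_s\in R[X_1,\dots,X_n]$ have degree at most $d$.
Put $D=(2n^2)^nd$ and $E=(n+1)^{n+1}D^n$. There is a non-zero $\Delta\in R$ with the following property.
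For every Henselian DVR $\cO\supseteq R$, every integer $\gamma\ge0$, and every $x\in\cO^n$ with
$$v(f(x))>E\gamma+v(\Delta),$$
there is $y\in\cO^n$ with $f(y)=0$ and $v(y-x)>\gamma$.

If $R=\ZZ$ and the $f_i$ have height at most $h$, then $\Delta$ can be chosen so that
$$\log|\Delta|\le(h+1)D^{O(n^3)}$$
and every prime power dividing $\Delta$ has logarithm at most $(h+1)D^{O(n^2)}$.
\end{theorem}

\begin{proof}
Replace $R$ by the subring generated by the coefficients. Its fraction field $K$ is then
finitely generated, and we embed it in $\CC$. We may assume that some $f_i$ is non-zero.
Passing to a maximal $K$-linearly independent subset does not change the zeros and does not
decrease $v(f(x))$. So we may also assume that all $f_i$ are non-zero and that $s\le(d+1)^n\le D^n$.

Let $(g_\alpha,Q_\alpha)$ be the charts of Theorem~\ref{thm:cover}.
After multiplying by constants, they are charts over $R$. Let $\cU$ consist of
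\begin{itemize}
\item the variables $X_1,\dots,X_n$;
\item all quotients $f_j/f_i$;
\item all quotients $Q_\alpha^2/g_{\alpha,i}$, where $g_{\alpha,i}$ is an entry of $g_\alpha$.
\end{itemize}
Let $\Delta$ be a non-zero common multiple of the elements $\Delta(f_i,\cU)$ of Theorem~\ref{thm:ev},
the least one if $R=\ZZ$.

Suppose that $x\in\cO^n$ and that $f$ has no zero $y\in\cO^n$ with $v(y-x)>\gamma$.
We must show that $v(f(x))\le E\gamma+v(\Delta)$.
Certainly $f(x)\ne0$. Take $m>\max\{\gamma,v(f(x))\}$.
Moving $x$ within $x+\pi^m\cO^n$ changes neither our assumption nor $v(f(x))$.
This ball is Zariski dense, so we may assume that no $f_i$ and no $g_{\alpha,i}$ vanishes at $x$.

Let $\varphi$ be a member of $f$ with $v(\varphi(x))=v(f(x))$.
By Lemma~\ref{lem:hensel}, $C_1(x,\gamma)$ fails in every chart.
So for each $\alpha$ there is an entry $g^*_\alpha$ of $g_\alpha$ with
$$v(g^*_\alpha(x))\le2v(Q_\alpha(x))+\gamma ;$$
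this is trivially true if $Q_\alpha(x)=0$. Put
$$\cU':=\{X_1,\dots,X_n\}\cup\{f_j/\varphi:1\le j\le s\}\cup\{Q_\alpha^2/g^*_\alpha:\text{all }\alpha\}.$$
Every $u\in\cU'$ satisfies $v(u(x))\ge-\gamma$.

We claim that $\varphi$ is invertible in $K[\cU']$.
If not, some homomorphism from $K[\cU']$ to an extension field of $K$ sends $\varphi$ to $0$.
Let $\xi$ be the image of $X$. From $f_j=(f_j/\varphi)\varphi$ we get $f(\xi)=0$.
So $\xi$ lies in the locus of some chart $\alpha$, which means that $g_\alpha(\xi)=0$ and $Q_\alpha(\xi)\ne0$.
But the identity $Q_\alpha^2=(Q_\alpha^2/g_\alpha^*)\,g_\alpha^*$ in $K[\cU']$ gives $Q_\alpha(\xi)^2=0$.
This contradiction proves the claim. Theorem~\ref{thm:ev} now yields
$$v(f(x))=v(\varphi(x))\le E\gamma+v(\Delta).$$

Finally, let $R=\ZZ$. By Corollary~\ref{cor:height}, we may take $H=(h+1)D^{O(n^2)}$ in Theorem~\ref{thm:ev}.
Also $|\cU|\le n+s^2+2nD^{n^2}$.
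So $\Delta$ is the least common multiple of at most $s|\cU|^n=D^{O(n^3)}$ integers, each of height at most
$(h+1)D^{O(n^2)}$. Both size bounds follow.
\end{proof}

The case $R=\ZZ$, $\gamma=0$ is the criterion of Birch and McCann, with a singly exponential bound.

\begin{corollary}\label{cor:bm}
Let $f\subseteq\ZZ[X]$, and let $\Delta$ be as in Theorem~\ref{thm:main}.
For every prime $p$ and every $N$ with $p^N\nmid\Delta$, the system $f$ has a zero in $\ZZ_p^n$
if and only if it has a zero modulo $p^N$.
In particular, there is an absolute constant $\kappa$ such that this holds whenever
$N\log p>(h+1)D^{\kappa n^2}$.
\end{corollary}

REMARKS:
\\ 1. The slope is at least $d^n$, as a familiar example shows. Take
$$f=(X_1^d,\ X_1-X_2^d,\ \dots,\ X_{n-1}-X_n^d),\qquad x_i=\pi^{\gamma d^{n-i}} .$$
The only zero is the origin, and $v(x)=\gamma$, while $v(f(x))=d^n\gamma$.
Since $\gamma$ is arbitrary, no smaller slope is possible.
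\\ 2. The precision must also be exponential. The system
$$X_1-p^a,\quad X_2-X_1^d,\quad\dots,\quad X_n-X_{n-1}^d,\quad X_n^d$$
has height $h=a\log p$ and no zero in $\ZZ_p^n$. It has a zero modulo $p^N$ with $N\log p=hd^n$.
\\ 3. The theorem applies with $R=\cO=k[[t]]$ for any field $k$ of characteristic $0$.
The slope $E$ is then independent of the coefficients, which may be arbitrary power series.

\section{Overall Algorithm}

The input is a system $f\subseteq\ZZ[X]$, a prime $p$, and an accuracy $\gamma\ge0$.
We compute the exact image of the zero set of $f$ under the reduction map
$\ZZ_p^n\to(\ZZ/p^{\gamma+1})^n$. With $\kappa$ as in Corollary~\ref{cor:bm}, set
$$N:=E\gamma+\big\lfloor(h+1)D^{\kappa n^2}/\log p\big\rfloor+1 .$$
Then $N>E\gamma+v_p(\Delta)$, and in particular $N\ge\gamma+1$.
A pair $(x,j)$, with $x\in\ZZ^n$, stands for the ball $x+p^j\ZZ_p^n$.
Start with the queue containing $(0,0)$.

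\begin{itemize}
\item PHASE 1: SUBDIVISION.
Take pairs $(x,j)$ from the queue until it is empty. Drop a pair if $C_0(x,j)$ holds.
Otherwise, keep it if $j=N$, and put its $p^n$ sub-balls of depth $j+1$ on the queue if $j<N$.
\item PHASE 2: OUTPUT.
Return the residues modulo $p^{\gamma+1}$ of the centers that were kept.
\end{itemize}

A ball containing a zero is never dropped, so every residue of a zero is returned.
Conversely, a center $x$ that is kept has $v_p(f(x))\ge N$.
By Theorem~\ref{thm:main}, it is congruent to a zero modulo $p^{\gamma+1}$.
The algorithm is therefore correct for every input.
It only evaluates $f$ at integer points. The charts and the integer $\Delta$ appear in the proof and
are never computed. Guessing one branch of the subdivision gives the following.

\begin{corollary}\label{cor:nexp}
The following problems are in {\rm NEXP}, with the prime $p$ and all constants written in binary,
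and the polynomials given by division-free arithmetic circuits:
\begin{enumerate}
\item decide whether a system of integer polynomials has a zero in $\ZZ_p^n$;
\item decide whether a projective variety, given by integer forms, has a $\QQ_p$-point.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\ell$ be the length of the input. Introduce a variable and an equation for each gate.
This gives an equivalent system over $\ZZ_p$ with $O(\ell)$ variables, degree at most $2$, and height $O(\ell)$.
By Corollary~\ref{cor:bm}, it suffices to guess and verify a zero modulo $p^N$, with
$N=2^{O(\ell^3\log\ell)}$. This proves (1).
For (2), a $\QQ_p$-point can be scaled so that all its coordinates are in $\ZZ_p$ and one of them is $1$.
Guess that coordinate and apply (1).
\end{proof}

\section{Conclusion}

We have shown that singly exponential precision suffices to decide and to locate the $p$-adic integer zeros of
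an arbitrary polynomial system. We have also determined the worst-case slope in Greenberg's theorem in
characteristic $0$, up to a factor depending only on the number of variables.
Three problems remain open:
\\(a) Our subdivision has singly exponential depth, but it may visit doubly exponentially many balls.
Can solvability over $\ZZ_p$ be decided in deterministic singly exponential time?
\\(b) Suppose that an affine variety has a $\QQ_p$-point. Does it have one whose coordinates have
valuations bounded below by minus a singly exponential quantity?
A positive answer would extend Corollary~\ref{cor:nexp} to the full existential theory of $\QQ_p$.
\\(c) For fixed $n$, the necessary precision lies between $hd^n$ and $(h+1)d^{O(n^2)}$, up to constant factors.
Closing this gap by our method would require charts of smaller height,
perhaps from an arithmetic version of Lemma~\ref{lem:reduced}.

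\end{document}
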